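# The Cheeger constant of supercritical percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimal edge cuts in large pieces of a stationary ergodic connected graph in $\mathbb R^d$. We show that the rescaled isoperimetric profile converges almost surely to that of an anisotropic perimeter. No independence and no quantitative connectivity are assumed. Compactness comes from an extension by local averages, which we estimate with the help of stationary flows and with a loss of integrability.

We apply this to supercritical bond percolation and prove Benjamini's conjecture that $n$ times the Cheeger constant of the giant component converges, in every dimension $d\ge2$. For $d\ge3$ this was known only for a modified constant. We also obtain the limit shapes of optimal sets, the asymptotics of the minimum bisection, and the same results for random geometric graphs down to the percolation threshold.

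**Contents.** 1 Introduction · 2 Preliminaries · 3 Extension and Compactness · 4 Construction of Optimal Cuts · 5 Sample Geometries · 6 Application to Cheeger Constants and Bisections · Nomenclature

## 1 Introduction

In 2003 and 2004, Benjamini and Mossel [4] and Mathieu and Remy [22] found the order of the Cheeger constant of the giant component of supercritical percolation. In a box of size $n$ it is $1/n$, as for the full lattice. Their estimates were refined in [5, 26] and became a basic tool for random walks on the cluster. Benjamini conjectured that the constant, multiplied by $n$, has a limit; see [27, 16].

In 2012 Procaccia and Rosenthal [27] proved concentration on the torus. In 2015 Biskup, Louidor, Procaccia and Rosenthal [6] obtained the limit in the plane for a modified constant, in which edges leaving the box also count as boundary. Gold [16] treated a modified constant for $d\geq3$, with sets occupying at most a fraction $1/d!$ of the cluster, and Dembin [13] treated the anchored profile. For $d=2$, Gold [17] proved the conjecture without modification. To our knowledge it has remained open for $d\ge3$.

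### The Problem

Let $d\ge2$ and let $\hat G$ be one of the following random graphs.

- **(B)** The open edges of Bernoulli bond percolation on $\mathbb Z^d$ with $p>p_c$.
- **(P)** A Poisson process of intensity $\lambda>\lambda_c$ in $\mathbb R^d$, with edges between points at distance at most $1$.

We write $\hat G[B]$ for the subgraph induced on the vertices in $B$. For a set $A$ of vertices of a finite graph, $\partial A$ is the set of edges of that graph with exactly one endpoint in $A$. Let $Q=(-1,1)^d$ and let $\mathcal C_n$ be the largest component of $\hat G[n\overline Q]$. Its Cheeger constant is
$$
\Phi_n=\min\Big\{\frac{\#\partial A}{\#A}:\ A\subset\mathcal C_n,\ 0<\#A\le\tfrac12\#\mathcal C_n\Big\}.
$$

**Problem 1.1** (Benjamini)**.** Show that $n\Phi_n$ converges to a positive deterministic constant.

**Problem 1.2.** For which stationary random graphs does the cost of cutting off a prescribed fraction of the vertices have a deterministic scaling limit?

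Several neighbouring results are known. Following Kesten [21], Cerf and Théret [10] found the limit of minimal cuts between prescribed parts of the boundary, for independent capacities. Random surface energies have been homogenized under uniform coercivity [1, 9], and without it for planar percolation models [7, 8]. For geometric graphs, Cheeger cuts and bisections converge when the mean degree grows faster than logarithmically [15, 23]. For bounded mean degree, bounds on the order of the bisection cost are given in [24, Chapter 12].

The main obstacle is compactness. A cut may run through the holes of the cluster at no cost, so the number of its edges does not directly bound a Euclidean perimeter.

### Stationary Flows and the Isoperimetric Profile

**Assumption 1.3.** The group $\mathbb G$ is $\mathbb Z^d$ or $\mathbb R^d$, and $(\tau_a)_{a\in\mathbb G}$ is an ergodic measure preserving action on a probability space $(\Omega,\mathbb P)$. The random graph $G=G(\omega)$ is connected, has vertex set $V\subset\mathbb G$, and satisfies $G(\tau_a\omega)=G(\omega)-a$. Its edges have length at most $1$. The number of vertices in $[0,1)^d$ has expectation $\theta\in(0,\infty)$, and the sum of their degrees has finite expectation.

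The unique infinite component of $\hat G$ satisfies this assumption in both models [18, 24].

A function $F(x,y)=F(\omega;x,y)$ of ordered pairs of neighbours $x\sim y$ is *stationary* if $F(\tau_a\omega;x-a,y-a)=F(\omega;x,y)$. Stationary functions of a vertex are defined in the same way. A *flow* is a stationary $F$ with
$$
F(x,y)=-F(y,x),\qquad |F|\le1,\qquad \sum_{y\sim x}F(x,y)=0 .
$$
Its mean flux $\bar F$ and the *surface tension* $\beta$ are
$$
\bar F=\frac12\,\mathbb E\sum_{x\in V\cap[0,1)^d}\ \sum_{y\sim x}F(x,y)\,(y-x),\qquad \beta(\nu)=\sup_F\ \bar F\cdot\nu .
$$
The function $\beta$ is a seminorm. For a bounded Lipschitz domain $D$ and sets $E\subset D$ of finite perimeter we put
$$
P_\beta(E;D)=\int_{D\cap\partial^*E}\beta(\nu_E)\,d\mathcal H^{d-1},\qquad I_\beta(s)=\inf\{P_\beta(E;D):|E|=s|D|\}.
$$

Let $V_n=V\cap n\overline D$. Boundaries of subsets of $V_n$ are taken in $G[n\overline D]$. We write $A_n\to E$ if
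$$
\mu_n(A_n):=n^{-d}\sum_{x\in A_n}\delta_{x/n}\ \longrightarrow\ \theta\,1_E\,dx\quad\text{weakly}.
$$

**Theorem 1.4** (Solution of Problem 1.2)**.** *Under Assumption 1.3 the following holds almost surely. For every bounded Lipschitz domain $D$ and all integers $0\le k_n\le\#V_n$ with $k_n/\#V_n\to s$,*
$$
\lim_{n\to\infty}n^{1-d}\min\{\#\partial A:\ A\subset V_n,\ \#A=k_n\}=I_\beta(s).
$$
*If $\beta$ is a norm, every sequence of minimizers has a subsequence converging to a set that attains $I_\beta(s)$.*

*Proof.* This follows from Propositions 3.3 and 4.1 and Lemma 4.2; see Section 4.3. ∎

### Construction of the Extension

We take our approach from Heida's work on randomly perforated domains [20]. There, a function is extended by gluing local averages, and the averages are compared along weighted families of paths. Arbitrarily bad local geometry is admitted at the price of integrability: the extension maps $W^{1,p}$ to $W^{1,r}$ with $r<p$, which still gives compactness. Cuts correspond to $p=1$, where no exponent $r\ge1$ is left. We adapt the method in three steps.

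**Step 1: local averages.** We extend the indicator of a set of vertices by its averages over large balls. Connectedness and the ergodic theorem show that the extension takes the values $0$ and $1$ outside a small volume.

**Step 2: flows.** We replace the families of paths by stationary flows. They express the gradient of the extension as a bounded measure plus the divergence of a field that is small in $L^1$.

**Step 3: loss of integrability.** The contribution of that field to the extension is small only in weak $L^1$, hence locally in $L^r$ for $r<1$. This suffices because indicators are bounded.

A separate estimate excludes small sets and leads to the main theorem. For $D=Q$ or $D=\mathbb T^d=\mathbb R^d/\mathbb Z^d$ let
$$
h_\beta(D)=\inf\Big\{\frac{P_\beta(E;D)}{|E|}:\ 0<|E|\le\tfrac12|D|\Big\}.
$$

**Theorem 1.5** (Solution of Problem 1.1)**.** *Let $d\ge2$ and let $G$ be the infinite component in model* (B) *or* (P)*. Then $\beta$ is a norm, and almost surely*
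$$
\lim_{n\to\infty}n\Phi_n=\frac{h_\beta(Q)}{\theta}\in(0,\infty).
$$
*Every sequence of optimal sets has a subsequence converging to a set that attains $h_\beta(Q)$. For the same models on the torus $\mathbb R^d/n\mathbb Z^d$, $n$ times the Cheeger constant of the largest component converges in probability to $h_\beta(\mathbb T^d)/\theta$.*

*Proof.* We combine Propositions 3.3 and 4.1 with Corollary 5.4; see Sections 6.1 and 6.2. ∎

Let $\pi=\theta$ in model (B) and $\pi=\theta/\lambda$ in model (P). Let $b_n$ be the least number of edges joining two halves of the vertex set of $\hat G[n\overline Q]$, where the sizes of the halves differ by at most one.

**Corollary 1.6.** *With $D=Q$, almost surely*
$$
\lim_{n\to\infty} n^{1-d}b_n=\inf\{I_\beta(s):\ s\in[0,1],\ \pi|2s-1|\le1-\pi\}.
$$
*The limit is positive if and only if $\pi>\frac12$.*

### Discussion: Scope of the Method

In model (P), rotation invariance gives $\beta=\beta_0|\cdot|$. Hadwiger's inequality $P(E;(0,1)^d)\ge4|E|(1-|E|)$ for the Euclidean perimeter [19] then shows that the limit for the box is $\beta_0/\theta$. In model (B) we do not determine the continuum minimizers. We obtain no rate of convergence in either model.

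Theorem 1.4 applies to every ergodic percolation model on $\mathbb Z^d$ with a unique infinite cluster. For the Cheeger constant of such a model one would also need a bound on small sets such as Corollary 5.4.

### Notes

**Structure of the article.** Section 2 collects the ergodic tools. Section 3 contains the extension and the lower bound, and Section 4 the upper bound. Section 5 treats small sets in the two models. Section 6 proves Theorem 1.5 and Corollary 1.6.

**Borrowed arguments.** The passage from a convex cell problem to cuts by the coarea formula is known from periodic media [11]. The proof of Lemma 3.2 follows Allard's constancy lemma [2] and an argument of De Philippis and Rindler [14]. Section 5 is a variant of the block arguments in [22, 5, 26], and Lemma 5.2 uses the method of Timár [29].

**A remark on notation.** We write $\#A$ for cardinality, $|E|$ for Lebesgue measure and $B_r(z)$ for balls. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

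## 2 Preliminaries

Assumption 1.3 is in force throughout Sections 2–4.

### 2.1 Stationary Measures

Let $m$ be a $\mathbb G$-stationary random measure, possibly vector valued, with $\mathbb E|m|([0,1)^d)<\infty$. We write $\langle m\rangle=\mathbb E\,m([0,1)^d)$ and identify fields with the measures having them as densities. The ergodic theorem [12] states that
$$
n^{-d}\int\varphi(x/n)\,dm(x)\to\langle m\rangle\int\varphi\qquad\text{for }\varphi\in C_c(\mathbb R^d),\tag{2.1}
$$
almost surely and in $L^1(\mathbb P)$.

Fix a smooth probability density $\rho$ supported in $B_1(0)$, and put $\rho_L=L^{-d}\rho(\cdot/L)$. The $L^1$ statement gives
$$
\varepsilon_m(L):=\big\langle\,|\rho_L*m-\langle m\rangle|\,\big\rangle\to0\qquad(L\to\infty).\tag{2.2}
$$

We identify a stationary function $f(x,y)$ of neighbours with the measure $\frac12\sum_x\sum_{y\sim x}f(x,y)\delta_x$. Stationarity gives the mass transport identity $\langle f(x,y)\rangle=\langle f(y,x)\rangle$.

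### 2.2 Flows and Duality

**Lemma 2.1.** *For every $\nu\in\mathbb R^d$,*
$$
\beta(\nu)=\inf_\phi\big\langle\,|\nu\cdot(y-x)+\phi(y)-\phi(x)|\,\big\rangle,
$$
*where $\phi$ ranges over bounded stationary functions of a vertex.*

*Proof.* With the norm $\langle|f|\rangle$, the integrable stationary functions of neighbours form the $L^1$ space of a finite Palm measure. The infimum is the distance from $\nu\cdot(y-x)$ to the subspace of functions $\phi(y)-\phi(x)$. By the Hahn–Banach theorem it equals the maximum of $\langle F(x,y)\,\nu\cdot(y-x)\rangle$ over stationary $F$ with $|F|\le1$ that annihilate this subspace.

By mass transport we may replace $F$ by its antisymmetric part. Then
$$
\langle F(x,y)(\phi(y)-\phi(x))\rangle=-\mathbb E\sum_{x\in V\cap[0,1)^d}\phi(x)\sum_{y\sim x}F(x,y).
$$
This vanishes for all $\phi$ exactly when $F$ is a flow. ∎

For $A\subset V$ and a flow $F$ define
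$$
\mathbf V_A=\sum_{x\in A}\delta_x,\qquad
\mathbf F_A=\sum_{\text{edges }\{x,y\}\subset A}F(x,y)\,(y-x)\int_0^1\delta_{x+t(y-x)}\,dt .
$$
We omit the index if $A=V$. Then $\langle\mathbf V\rangle=\theta$ and $\langle\mathbf F\rangle=\bar F$. Moreover $|\mathbf F_A|\le\mathbf L$, where $\mathbf L$ is the sum of the length measures of all edges. Since $F$ has zero sum at each vertex,
$$
\operatorname{div}\mathbf F_A=-\sum_{x\in A}\ \sum_{y\sim x,\ y\notin A}F(x,y)\,\delta_x .\tag{2.3}
$$

### 2.3 Typical Sequences

Fix a countable family $\mathscr F$ of flows whose mean fluxes are dense among all mean fluxes. For $\nu\in\mathbb Q^d$ and $j\in\mathbb N$, fix a function $\phi_{\nu,j}$ that attains the infimum in Lemma 2.1 up to $1/j$.

Put $g_L=1+\rho_L*(\mathbf V+\mathbf L)$. Let $\chi_{L,K}(z)$ be the indicator of the event that some two vertices in $\overline B_{L+1}(z)$ are not joined by a path in $B_K(z)$. Since $G$ is connected and locally finite,
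$$
\langle\chi_{L,K}\rangle\to0\qquad(K\to\infty).\tag{2.4}
$$

**Definition 2.2.** Let $n$ run through an infinite subset of $\mathbb N$. A sequence of environments $(\omega_n)$ is *typical* if (2.1), with $m$ evaluated at $\omega_n$, holds for the following countable family:

- the measure $\mathbf V$, and the functions of neighbours $1$ and $|\nu\cdot(y-x)+\phi_{\nu,j}(y)-\phi_{\nu,j}(x)|$;
- the fields $\chi_{L,K}$, $(g_L-M)_+$, $|\rho_L*\mathbf V-\theta|$ and $|\rho_L*\mathbf F-\bar F|$, for $L,K,M\in\mathbb N$ and $F\in\mathscr F$.

We also require that the $\omega_n$ avoid the null set on which one of the defining properties of $G$, $\mathscr F$ or $\phi_{\nu,j}$ fails.

The constant sequence $\omega_n=\omega$ is almost surely typical. If the $\omega_n$ are random, each with law $\mathbb P$, then (2.1) holds in probability. In that case every subsequence has a further subsequence that is almost surely typical. We need this second fact only for the torus.

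From now on $(\omega_n)$ is typical, and objects with index $n$ refer to $\omega_n$. The bound $g_L\le M+(g_L-M)_+$ gives, for every cube $O$ and uniformly in measurable $Z\subset O$,
$$
\int_Z g_L(nz)\,dz\le M|Z|+|O|\,\langle(g_L-M)_+\rangle+o(1).\tag{2.5}
$$

## 3 Extension and Compactness

### 3.1 Extension by Local Averages

For $u:V\to\mathbb R$, let $\mathcal U_Lu(z)$ be the average of $u$ over $V\cap\overline B_{L+1}(z)$, or $0$ if that set is empty. For $A_n\subset V_n$ we define the cut measure
$$
\sigma_n=n^{1-d}\sum_{\{x,y\}\in\partial A_n,\ x\in A_n}\delta_{x/n}.
$$

**Lemma 3.1** (Extension estimate)**.** *Let $A_n\subset V_n$ satisfy $\#\partial A_n\le Cn^{d-1}$. There are integers $L_n\to\infty$ with $L_n=o(n)$ such that*
$$
U_n(z)=(\mathcal U_{L_n}1_{A_n})(nz),\qquad X_n^F(z)=(\rho_{L_n}*\mathbf F_{A_n})(nz)
$$
*have the following properties for all open $O\Subset D$ and all $F\in\mathscr F$.*

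1. *The measure of $\{z\in O:U_n(z)\notin\{0,1\}\}$ tends to $0$.*
2. *$\rho_{L_n/n}*\mu_n(A_n)-\theta U_n\to0$ in $L^1(O)$.*
3. *$X^F_n-U_n\bar F\to0$ in $L^1(O)$.*
4. *$|\operatorname{div}X_n^F|\le\rho_{L_n/n}*\sigma_n$ in $O$ for large $n$.*

*Proof.* First fix $L$. Let $Z_n$ be the set of $z\in O$ for which $\overline B_{L+1}(nz)$ meets both $A_n$ and $V\setminus A_n$.

If $z\in Z_n$ and $\chi_{L,K}(nz)=0$, then a path in $B_K(nz)$ joins these two sets. For large $n$ this ball lies in $nD$, so it contains an edge of $\partial A_n$. Hence
$$
|Z_n|\le n^{-d}\,|B_K|\,\#\partial A_n+\int_O\chi_{L,K}(nz)\,dz .
$$
Letting first $n\to\infty$ and then $K\to\infty$, we obtain $|Z_n|\to0$ from (2.4).

For $z\in O\setminus Z_n$ the value $\mathcal U_L1_{A_n}(nz)$ is $0$ or $1$. Every edge meeting $B_L(nz)$ has both endpoints in $\overline B_{L+1}(nz)$. Therefore
$$
(\rho_L*\mathbf F_{A_n})(nz)=\mathcal U_L1_{A_n}(nz)\,(\rho_L*\mathbf F)(nz)\qquad\text{on }O\setminus Z_n.
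$$
On $Z_n$ we use $|\rho_L*\mathbf F_{A_n}|+|\bar F|\le Cg_L$ and (2.5). Together these give
$$
\limsup_{n\to\infty}\int_O\big|\rho_L*\mathbf F_{A_n}-\bar F\,\mathcal U_L1_{A_n}\big|(nz)\,dz\le|D|\,\varepsilon_{\mathbf F}(L).
$$
The same argument applies with $\mathbf V,\theta$ in place of $\mathbf F,\bar F$. Note that $(\rho_L*\mathbf V_{A_n})(n\,\cdot)=\rho_{L/n}*\mu_n(A_n)$.

We now exhaust $D$ by countably many sets $O$ and let $L_n\to\infty$ sufficiently slowly. By (2.2), a diagonal argument gives 1–3.

Property 4 follows from (2.3) and $|F|\le1$. Edges leaving $n\overline D$ do not contribute on $O$, since $L_n=o(n)$. ∎

### 3.2 Loss of Integrability

**Lemma 3.2.** *Let $O\subset\mathbb R^d$ be bounded and open, let $w_1,\dots,w_d$ be a basis of $\mathbb R^d$, and let $U_n:O\to[0,1]$ be measurable. Suppose that there are smooth vector fields $X_n^i$ with*
$$
\sup_n\|\operatorname{div}X_n^i\|_{L^1(O)}<\infty,\qquad\|X_n^i-U_nw_i\|_{L^1(O)}\to0 .
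$$
*Then $(U_n)$ is precompact in $L^1_{\rm loc}(O)$.*

*Proof.* Taking linear combinations, we may assume that $w_i=e_i$ is the standard basis. For $\zeta\in C_c^\infty(O)$ put
$$
f_n^i=\operatorname{div}(\zeta X_n^i),\qquad r_n^i=\zeta\,(U_ne_i-X^i_n).
$$
These are bounded functions with support in $\operatorname{supp}\zeta$. The $f_n^i$ are bounded in $L^1$, and $r_n^i\to0$ in $L^1$.

We have $\partial_i(\zeta U_n)=f_n^i+\operatorname{div}r_n^i$. With the fundamental solution $\Gamma$ of the Laplacian it follows that
$$
\zeta U_n=\sum_i\partial_i\Gamma*f_n^i+\sum_{i,j}\partial_i\partial_j\Gamma*(r_n^i)_j .
$$
The first sum is precompact in $L^1_{\rm loc}$ by the Kolmogorov–Riesz criterion, because $\nabla\Gamma$ is locally integrable. The operators $\partial_i\partial_j\Gamma*$ are of weak type $(1,1)$ by the Calderón–Zygmund theorem [28, Chapter II]. So the second sum tends to zero in weak $L^1$, and hence in measure.

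Thus every subsequence of $(\zeta U_n)$ has a further subsequence that converges in measure. It converges in $L^1$ because the functions are uniformly bounded. ∎

### 3.3 The Lower Bound

**Proposition 3.3.** *Let $\beta$ be a norm and let $A_n\subset V_n$ satisfy $\#\partial A_n\le Cn^{d-1}$. Along a subsequence, $\sigma_n$ converges weakly to a measure $\sigma$, and $A_n\to E$ for a set $E$ of finite perimeter in $D$. Moreover,*
$$
P_\beta(E;\cdot)\le\sigma\quad\text{as measures on }D.\tag{3.1}
$$
*In particular $P_\beta(E;D)\le\lim n^{1-d}\#\partial A_n$ along this subsequence.*

*Proof.* Since $\beta$ is a norm, the mean fluxes of $\mathscr F$ span $\mathbb R^d$. By Lemma 3.1(3,4) and Lemma 3.2, a subsequence of $(U_n)$ converges in $L^1_{\rm loc}(D)$. By Lemma 3.1(1), the limit is an indicator $1_E$.

Lemma 3.1(2) gives $\mu_n(A_n)\to\theta1_E\,dx$ vaguely in $D$. No mass escapes to $\partial D$, because $\mu_n(A_n)\le\mu_n(V_n)\to\theta1_D\,dx$. Hence $A_n\to E$.

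We pass to a further subsequence along which $\sigma_n\to\sigma$. For $\varphi\in C_c^\infty(D)$ and $F\in\mathscr F$, Lemma 3.1(3,4) yields
$$
\Big|\int_E\bar F\cdot\nabla\varphi\Big|=\lim_n\Big|\int\varphi\operatorname{div}X_n^F\Big|\le\int|\varphi|\,d\sigma .
$$
Therefore $|\bar F\cdot D1_E|\le\sigma$. Using a basis of mean fluxes, we see that $E$ has finite perimeter in $D$.

The density of $\sigma$ with respect to $|D1_E|$ is thus almost everywhere at least $|\bar F\cdot\nu_E|$. Taking the supremum over the countable family $\mathscr F$ gives (3.1). ∎

## 4 Construction of Optimal Cuts

In this section $\beta$ may be degenerate.

### 4.1 Recovery of a Given Set

**Proposition 4.1.** *For every $E\subset D$ of finite perimeter there are sets $A_n\subset V_n$ with $A_n\to E$ and*
$$
\limsup_{n\to\infty} n^{1-d}\#\partial A_n\le P_\beta(E;D).
$$

*Proof.* Let $0<\delta<1/16$. We use strict approximation in $BV(D)$, Reshetnyak's continuity theorem [3], and the density of $C^\infty(\overline D)$ in $W^{1,1}(D)$. They provide $v\in C_c^\infty(\mathbb R^d)$ with
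$$
\|v-1_E\|_{L^1(D)}\le\delta,\qquad\int_D\beta(\nabla v)\le P_\beta(E;D)+\delta .
$$
Choose a finite smooth partition of unity $(\zeta_k)$ on $\overline D$ and vectors $\nu_k\in\mathbb Q^d$ with $|\nabla v-\nu_k|\le\delta$ on $\operatorname{supp}\zeta_k$. Let $\phi_k=\phi_{\nu_k,j}$ with $1/j\le\delta$, and put
$$
u_n(x)=v(x/n)+\frac1n\sum_k\zeta_k(x/n)\,\phi_k(x),\qquad x\in V_n.
$$
The $\phi_k$ are bounded. Hence, uniformly over neighbours $x,y\in V_n$,
$$
n|u_n(y)-u_n(x)|\le\sum_k\zeta_k(x/n)\,\big|\nu_k\cdot(y-x)+\phi_k(y)-\phi_k(x)\big|+\delta+O(1/n).
$$
Summing over the edges and using typicality, we obtain
$$
\limsup_n\ n^{1-d}\sum_{\text{edges}}|u_n(y)-u_n(x)|\le\sum_k\int_D\zeta_k\,\beta(\nu_k)+C\delta\le P_\beta(E;D)+C\delta ,
$$
where $C$ does not depend on $\delta$.

The sum over the edges equals $\int_{\mathbb R}\#\partial\{u_n>t\}\,dt$. With $\eta=\sqrt\delta$, we can therefore choose $t_n\in(\eta,1-\eta)$ such that $A_n=\{u_n>t_n\}$ satisfies
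$$
\limsup_n n^{1-d}\#\partial A_n\le\frac{P_\beta(E;D)+C\delta}{1-2\eta}.
$$

For large $n$ we have $v(x/n)>\eta/2$ on $A_n$ and $v(x/n)<1-\eta/2$ on $V_n\setminus A_n$. This implies
$$
|1_{A_n}(x)-v(x/n)|\le\frac2\eta\,\min\{|v|,|1-v|\}(x/n).
$$
Consequently
$$
\limsup_n\ n^{-d}\sum_{x\in V_n}|1_{A_n}(x)-v(x/n)|\le\frac{2\theta\delta}{\eta}=2\theta\sqrt\delta .
$$
A diagonal argument as $\delta\to0$ completes the proof. ∎

### 4.2 Adjusting the Volume

**Lemma 4.2.** *For every $c_0>0$ there is $C$ such that the following holds for large $n$. If $Y\subset V_n$ and $m$ is an integer with*
$$
0\le m\le\min\{c_0n^d,\ \#Y-c_0n^d\},
$$
*then there is $S\subset V_n$ with $\#(S\cap Y)=m$ and $\#\partial S\le Cm^{1-1/d}$.*

*Proof.* The graph $G[n\overline D]$ has at most $Cn^d$ vertices and edges. Let $1\le\ell\le n$ be an integer. Averaging over integer translations, we find a tiling by half-open cubes of side $\ell$ that cuts at most $Cn^d/\ell$ of these edges.

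Call a cube *crowded* if it contains more than $\Lambda\ell^d$ points of $V_n$, or if more than $\Lambda\ell^{d-1}$ of the edges leave it. The crowded cubes have total volume at most $Cn^d/\Lambda$. The number of vertices in them is bounded by the integral of $g_1$ over their $1$-neighbourhood. By (2.5) we can fix $\Lambda\ge\max\{1,c_0\}$, independently of $\ell$ and of large $n$, so that this number is at most $c_0n^d/2$.

At most $C(n/\ell)^d$ cubes meet $n\overline D$. Hence every $Y'\subset V_n$ with $\#Y'\ge c_0n^d$ has at least $c\ell^d$ points in some uncrowded cube.

Start with $S=\emptyset$. At each step put $Y'=Y\setminus S$ and $m'=m-\#(S\cap Y)$. If $m'\ge\Lambda$, take $\ell=\lfloor(m'/\Lambda)^{1/d}\rfloor$ and add to $S$ the points of $V_n$ in such a cube. This reduces $m'$ by at least a fixed fraction, keeps it nonnegative, and adds at most $C(m')^{1-1/d}$ boundary edges. The costs of these steps sum geometrically to at most $Cm^{1-1/d}$.

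Once $m'<\Lambda$, we add $m'$ single vertices of $Y'$ of degree at most $C$. They exist because $\#Y'\ge c_0n^d$. ∎

### 4.3 Proof of Theorem 1.4

Let $0<s<1$, let $E$ have finite perimeter and $|E|=s|D|$, and take $A_n$ from Proposition 4.1. Then $\#A_n-k_n=o(n^d)$. We apply Lemma 4.2 with $Y=V_n\setminus A_n$ and pass to $A_n\cup S$, or with $Y=A_n$ and pass to $A_n\setminus S$. This makes the cardinality exactly $k_n$ at the cost of $o(n^{d-1})$ further edges.

For $s=0$ or $s=1$ we do the same, starting from $\emptyset$ or $V_n$. In all cases the upper limit is at most $I_\beta(s)$.

If $\beta(\nu)=0$ for some $\nu\ne0$, half-spaces with normal $\nu$ show that $I_\beta\equiv0$, and we are done. Otherwise Proposition 3.3 applies to every subsequence of minimizers. Each limit $E$ has $|E|=s|D|$. This gives the lower bound and shows that $E$ attains $I_\beta(s)$.

The proof applies equally when $n$ runs through a subsequence. ∎

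## 5 Sample Geometries

We return to the models (B) and (P).

### 5.1 Local Uniqueness

A closed cube $B$ with integer corners and side $L$ is *fine* if $\hat G[B]$ has a component that comes within distance $1$ of all $2d$ faces, and every other component has diameter less than $L/4$. We call the former its *main component*.

**Theorem 5.1** ([25]; see also [18, §7.4] and [24, Chapter 10])**.** *In both models there is $c>0$ such that, for large $L$, a cube of side $L$ is fine with probability at least $1-e^{-cL}$.*

### 5.2 Separating Sets of Blocks

Let $\mathbb B$ be $\{1,\dots,N\}^d$ or $(\mathbb Z/N\mathbb Z)^d$ with $N\ge5$, with nearest-neighbour edges. Two points are *$*$-adjacent* if their $\ell^\infty$-distance is $1$.

**Lemma 5.2.** *Let $X,Y\subset\mathbb B$ be connected and $X\cup Y=\mathbb B$. Suppose that no edge joins $X\setminus Y$ to $Y\setminus X$. Then $T=X\cap Y$ has at most $d+1$ $*$-components, and*
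$$
\#T\ge c(d)\min\{\#X,\#Y\}^{1-1/d}.
$$

*Proof.* Let $T_1$ be a union of $*$-components of $T$. Let $\Pi(T_1)$ be the $\mathbb Z_2$-valued indicator of the edges between $T_1$ and $X\setminus Y$.

A unit square that meets $T_1$ does not meet $T\setminus T_1$. On such a square, $\Pi(T_1)$ is the gradient of $1_{X\setminus Y}$. On all other unit squares it vanishes. So $\Pi(T_1)$ sums to zero around every unit square. It is therefore always a gradient in the box. On the torus it is a gradient if its sums along $d$ fixed coordinate circles vanish.

Suppose that $\Pi(T_1)=\nabla\psi$ with $\psi:\mathbb B\to\mathbb Z_2$. Then $\psi$ is constant on $Y$, and $\psi+1_{T_1}$ is constant on $X$. Hence $1_{T_1}$ is constant on $T$, that is, $T_1\in\{\emptyset,T\}$.

The map $T_1\mapsto\Pi(T_1)$ is $\mathbb Z_2$-linear. We have shown that at most $d$ linear conditions cut its domain down to dimension at most one. So there are at most $d+1$ components.

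Finally, every edge leaving $X\setminus Y$ ends in $T$. The edge-isoperimetric inequality in $\mathbb B$ gives
$$
2d\,\#T\ge c\min\{\#X-\#T,\ \#Y\}^{1-1/d}.
$$
This implies the stated bound, which is immediate if $\#T\ge\#X/2$. ∎

### 5.3 Exclusion of Small Bottlenecks

Let $\Lambda_n$ be either a closed cube with integer corners and side in $[n/2,2n]$, or the torus $\mathbb R^d/n\mathbb Z^d$. We write $\hat G[\Lambda_n]$ for the model on $\Lambda_n$.

**Proposition 5.3.** *There are $c,C_1>0$ such that, for large $n$, the following holds with probability at least $1-n^{-2}$. If $A,A'$ are disjoint connected vertex sets of $\hat G[\Lambda_n]$, each with at least $m\ge C_1\log^2n$ vertices, then*
$$
\#\partial A\ge c\,m^{1-1/d}.
$$

*Proof.* **Step 1: good blocks.** Let $L$ be a large integer. Divide each coordinate range into intervals with integer endpoints and lengths in $[L,2L]$. This covers $\Lambda_n$ by closed blocks $B_z$, $z\in\mathbb B$. Let $\tilde B_z$ be the union of $B_z$ and its $*$-adjacent blocks.

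Call $z$ *good* if all cubes of side $L$ with integer corners in $\tilde B_z$ are fine, and *bad* otherwise. By Theorem 5.1, $z$ is bad with probability at most $\epsilon=CL^de^{-cL}$.

Let $z$ be good, and take two such cubes that differ by a unit translation. The main component of the first contains a path of diameter at least $L-4$ in their intersection, so it meets the main component of the second. Hence all main components lie in one component $K_z$ of $\hat G[\tilde B_z]$.

The component $K_z$ meets every block in $\tilde B_z$. It also contains every path in $\hat G[\tilde B_z]$ of diameter at least $L/4$, because a subpath of diameter in $[L/4,L/4+1]$ fits into one of the cubes.

**Step 2: a union bound.** There are at most $Cn^da^k$ $*$-connected sets of $k$ blocks, where $a=a(d)$. Blocks at mutual $\ell^\infty$-distance at least $4$ are bad independently. So a given set of $k$ blocks has at least $k/2$ bad ones with probability at most $2^k\epsilon^{k/(2\cdot7^d)}$. Fix $L$ so large that $2a\,\epsilon^{1/(2\cdot7^d)}\le e^{-1}$.

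In both models, a given set of $k$ blocks contains more than $t$ vertices with probability at most $e^{Ck-t}$. Thus there is $C_0$ such that, with probability at least $1-n^{-2}$, every $*$-connected set of $k$ blocks has two properties:

- (a) it contains at most $C_0\max\{k,\log n\}$ vertices;
- (b) if $k\ge C_0\log n$, at least half of its blocks are good.

We work on this event.

**Step 3: a separating set.** Let $\hat A$ be the set of $z$ for which $B_z$ meets a segment joining two neighbouring vertices of $A$. Define $\hat A'$ likewise. Both sets are connected in $\mathbb B$. For large $C_1$, property (a) shows that both have at least $m/C_0$ elements, and that neither $A$ nor $A'$ is contained in a single $\tilde B_z$.

Call $z$ *touched* if $\hat G[\tilde B_z]$ contains an edge of $\partial A$. Suppose that $z\in\hat A$ is good and not touched. A path in $A$ runs from within distance $1$ of $B_z$ to the outside of $\tilde B_z$. Its initial part has diameter at least $L-2$, so $A$ meets $K_z$. As $z$ is not touched, $K_z\subset A$.

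It follows that all neighbours of $z$ belong to $\hat A$. It also follows that $z\notin\hat A'$, since otherwise $A'$ would meet $K_z$ by the same argument.

Let $W$ be the union of the components of $\mathbb B\setminus\hat A$ that meet $\hat A'$. Let $W^+$ be the set of points outside $W$ that have a neighbour in $W$. Put
$$
X=\mathbb B\setminus W,\qquad Y=\hat A'\cup W\cup W^+ .
$$
These sets contain $\hat A$ and $\hat A'$ respectively, and they satisfy the hypotheses of Lemma 5.2. Every point of $T=X\cap Y$ lies in $\hat A$, and it either lies in $\hat A'$ or has a neighbour outside $\hat A$. So every point of $T$ is bad or touched.

By Lemma 5.2, $T$ has a $*$-component of size $k\ge cm^{1-1/d}$. For large $C_1$ we have $k\ge C_0\log n$. By (b), at least $k/2$ of its points are touched. One edge touches at most $4^d$ points, which proves the claim. ∎

**Corollary 5.4.** *On the event of Proposition 5.3, at most one component of $\hat G[\Lambda_n]$ has $C_1\log^2n$ or more vertices. For every component $\mathcal C$ and every $A\subset\mathcal C$ with $\#A\le\frac12\#\mathcal C$,*
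$$
\#\partial A\ge c\,\psi(\#A),\qquad\psi(k):=\min\Big\{k^{1-1/d},\ \frac{k}{\log^2n}\Big\}.\tag{5.1}
$$

*Proof.* The first claim holds because a component has empty boundary.

If $A$ and $\mathcal C\setminus A$ are both nonempty and connected, (5.1) follows from Proposition 5.3 when $\#A\ge C_1\log^2n$, and from $\#\partial A\ge1$ otherwise.

The function $\psi$ is increasing and subadditive. Let $A$ be connected, and let $A_i'$ be the components of $\mathcal C\setminus A$. Each $A_i'$ has a connected complement in $\mathcal C$. Therefore
$$
\#\partial A=\sum_i\#\partial A_i'\ge c\sum_i\psi\big(\min\{\#A_i',\ \#\mathcal C-\#A_i'\}\big).
$$
If some $A_i'$ contains more than half of $\mathcal C$, its term is at least $\psi(\#A)$. Otherwise the sum is at least $\psi(\#\mathcal C-\#A)\ge\psi(\#A)$.

For general $A$ we sum over its components. ∎

## 6 Application to Cheeger Constants and Bisections

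### 6.1 Proof of Theorem 1.5 in the Box

Let $D=Q$. Almost surely the constant sequence is typical and, by the Borel–Cantelli lemma, Corollary 5.4 applies to $\Lambda_n=n\overline Q$ for all large $n$.

**Step 1: the giant component.** A vertex of $V_n$ at distance more than $\sqrt n$ from the boundary of the box lies in a component of $\hat G[n\overline Q]$ with at least $\sqrt n$ vertices. There is only one such component, so it is $\mathcal C_n$. Thus $\mathcal C_n$ is a component of $G[n\overline Q]$, and
$$
\#(V_n\setminus\mathcal C_n)=o(n^d).
$$
In particular, intersecting sets $A_n\subset V_n$ with $\mathcal C_n$ does not increase their boundary and does not change their limit.

**Step 2: the upper bound.** Let $E$ have finite perimeter and $0<|E|\le|Q|/2$. Take $A_n$ from Proposition 4.1. The smaller of the sets $A_n\cap\mathcal C_n$ and $\mathcal C_n\setminus A_n$ is admissible for $\Phi_n$ and has $\theta|E|n^d+o(n^d)$ vertices. Hence
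$$
\limsup_n n\Phi_n\le h_\beta(Q)/\theta<\infty .
$$

**Step 3: positivity.** By (5.1), every admissible $A$ satisfies
$$
n\,\frac{\#\partial A}{\#A}\ge c\min\Big\{\frac{n}{(\#A)^{1/d}},\ \frac n{\log^2n}\Big\}.\tag{6.1}
$$
Since $\#A\le Cn^d$, we get $\liminf n\Phi_n>0$. Step 2 now gives $h_\beta(Q)>0$. Testing with half-spaces through the origin shows that $\beta$ is a norm.

**Step 4: the lower bound.** Let $A_n$ be optimal for $\Phi_n$. Step 2 gives $\#\partial A_n\le Cn^{d-1}$. Together with (6.1), it also gives $\#A_n\ge cn^d$.

By Proposition 3.3, every subsequence has a further subsequence along which $A_n\to E$, where $0<|E|\le|Q|/2$, and along which
$$
\lim n\Phi_n=\lim\frac{n^{1-d}\,\#\partial A_n}{n^{-d}\,\#A_n}\ge\frac{P_\beta(E;Q)}{\theta|E|}\ge\frac{h_\beta(Q)}\theta .
$$
With Step 2, this proves the convergence and shows that $E$ attains $h_\beta(Q)$. ∎

### 6.2 Proof of Theorem 1.5 on the Torus

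Here $\mathcal C_n$ denotes the largest component on the torus. Cover $\mathbb T^d$ by the charts
$$
D_a=a+(-\tfrac14,\tfrac14)^d,\qquad a\in\{0,\tfrac13,\tfrac23\}^d .
$$
For large $n$, choose a cube $\Lambda_n^a$ with integer corners and side less than $n-2$ that contains the $n/10$-neighbourhood of $nD_a$. We copy the torus configuration to $\Lambda_n^a$ and complete it independently outside. This gives a whole-space environment $\omega_n^a$ with law $\mathbb P$.

We realize all these objects on one probability space. Every subsequence then has a further subsequence along which, almost surely, all $3^d$ sequences $(\omega_n^a)$ are typical and Corollary 5.4 eventually applies to the torus and to all $\Lambda_n^a$. It suffices to prove convergence along such a subsequence.

Whether a vertex lies in a component with at least $\sqrt n$ vertices is determined within distance $\sqrt n$ of it. For a vertex in $n\overline D_a$, the answer is therefore the same on the torus, in $\Lambda_n^a$ and in the whole space. By typicality, $V(\omega_n^a)$ meets $nD_a$. The uniqueness statement of Corollary 5.4 now shows that the graphs $\mathcal C_n$ and $G(\omega_n^a)$ coincide in $n\overline D_a$.

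For the upper bound, we repeat the proof of Proposition 4.1 with $v\in C^\infty(\mathbb T^d)$. We choose each $\zeta_k$ with compact support in one chart $D_a$, and we evaluate $\phi_k$ at $\omega_n^a$. All estimates are unchanged. As in Step 2 above, the upper limit is at most $h_\beta(\mathbb T^d)/\theta$.

For the lower bound, (6.1) again shows that optimal sets have at least $cn^d$ vertices. We apply Proposition 3.3 in each chart. The limit sets agree on overlaps, so they define one set $E\subset\mathbb T^d$. In each chart, (3.1) bounds $P_\beta(E;\cdot)$ by the weak limit of the cut measures on the torus. The bound therefore holds on all of $\mathbb T^d$, and we conclude as in Step 4. ∎

### 6.3 Proof of Corollary 1.6

Let $N_n$ be the number of vertices of $\hat G[n\overline Q]$. Almost surely $\#V_n/N_n\to\pi$.

Suppose that along a subsequence one half of an optimal bisection contains a fraction of $V_n$ tending to $s$. Then $\pi s\le\frac12$ and $\pi(1-s)\le\frac12$, which is the stated constraint. Theorem 1.4 gives the lower bound.

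Conversely, let $s$ satisfy the constraint. By the symmetry $I_\beta(s)=I_\beta(1-s)$ we may assume $s\le\frac12$. The vertices outside $V_n$ form components of size less than $C_1\log^2n$, and there are $(1-\pi+o(1))N_n$ such vertices. Hence there is a union $S_n$ of these components with
$$
\#S_n\le\lfloor N_n/2\rfloor,\qquad\#S_n=\big(\tfrac12-\pi s+o(1)\big)N_n .
$$
Apply Theorem 1.4 with $k_n=\lfloor N_n/2\rfloor-\#S_n$, and add $S_n$ to a minimizer. This yields a bisection with $(I_\beta(s)+o(1))n^{d-1}$ edges.

If $\pi\le\frac12$, then $s=0$ is admissible and the limit is zero. If $\pi>\frac12$, the admissible $s$ form a compact subinterval of $(0,1)$. Since $\beta$ is a norm, the relative isoperimetric inequality in $Q$ makes the limit positive. ∎

## Nomenclature

- $A_n\to E$, $\mu_n$, $V_n$: convergence of vertex sets, before Theorem 1.4
- $\beta$, $\bar F$, $P_\beta$, $I_\beta$: surface tension, mean flux, perimeter and profile, after Assumption 1.3
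- $\mathcal C_n$, $\Phi_n$, $h_\beta$: giant component and the Cheeger constants, Section 1
- $\mathbf F_A$, $\mathbf V_A$, $\mathbf L$: flux, vertex and length measures, Section 2.2
- $\mathscr F$, $g_L$, $\chi_{L,K}$, typical sequence: Section 2.3
- $\mathcal U_L$, $\sigma_n$: extension operator and cut measure, Section 3.1
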